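\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}
\numberwithin{lemma}{section}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fb}{\mathsf{f}}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\FS}{\operatorname{FS}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\ms}{\operatorname{ms}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\sect}[2]{\setcounter{section}{#1}\setcounter{equation}{0}\setcounter{lemma}{0}\begin{center}\S #1 \textsc{#2}\end{center}}

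\begin{document}
\title{\textsc{A Finiteness Theorem for the K-Energy Height}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\vspace{-15mm}

\begin{abstract}
Let $(X,L)$ be a polarized manifold over $\Qb$. Adding up the K-energy over all places and taking the infimum gives Odaka's modular height $h(X,L)$, a generalization of the Faltings height. Fix the Hilbert polynomial, and suppose that $(X,L)$ has finite automorphism group and a K\"ahler metric of constant scalar curvature. We prove that $h(X,L)$ dominates the height of the Chow form of a projective embedding of $X$. Consequently only finitely many such manifolds have bounded modular height and a field of definition of bounded degree. This extends the height finiteness theorem of Faltings from abelian varieties to all these manifolds, and in particular to canonically polarized, Calabi--Yau and K-stable Fano manifolds.
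\end{abstract}

\sect{0}{The Energies of K\"ahler Geometry over a Number Field}

Let $(X,L)$ be a polarized manifold of dimension $n\geq1$. Write
\begin{align*}
K=K_X,\qquad V=L^n,\qquad \mu=-nK\cdot L^{n-1}/V .
\end{align*}
In \cite{paul} Paul attaches an invertible sheaf $\cL_l$ and an energy to each coefficient $F_l(\lambda)$ of the weight of the Hilbert point. For $l=0$ these are the Chow bundle and Aubin's energy. For $l=1$ they are the CM bundle and the K-energy. Each energy is the logarithm of a metric on the corresponding sheaf, and for $l=0,1$ one expects stability to make this sheaf positive on the moduli space.

Over a number field such positivity has a concrete meaning. The energy, summed over all places, should be a height with only finitely many small points. For $l=0$ this is known.

\medskip\noindent\textbf{Theorem} (Zhang \cite{zhang}, see also Bost \cite{bost})
\emph{Let $X\subset\mathbb{P}^N$ be Chow semistable and defined over $\Qb$. The infimum of the normalized height of $X$ over all Hermitian lattices is a Weil height of the image of $X$ in the G.I.T. quotient, with respect to an ample line bundle.}
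\medskip

The height for $l=1$ was introduced by Odaka \cite{odaka}. An \emph{arithmetic model} $\phi$ of $(X,L)$ consists of a normal projective model $\cX$ over the integers of a number field $\KK$, a relatively ample $\mathbb{Q}$-line bundle $\cL$ extending $L$, and smooth positive metrics on $L$ at the infinite places. Give $K$ the metrics defined by the resulting K\"ahler volume forms, normalized to have mass one, and set
\begin{align}\label{height}
h(\phi):=\frac{1}{[\KK:\mathbb{Q}]\,V}\Big(\overline{K}_{\cX/\cO_\KK}\cdot\overline{\cL}^{\,n}+\frac{\mu}{n+1}\,\overline{\cL}^{\,n+1}\Big),\qquad h(X,L):=\inf_{\KK,\phi}h(\phi).
\end{align}
As a function of the metric at one infinite place, $h(\phi)$ is a positive multiple of the K-energy plus a constant. Over the function field of a curve the same formula gives the degree of the CM bundle. Replacing $L$ by a multiple does not change $h$. Odaka shows that this \emph{modular height} generalizes the Faltings height of an abelian variety, whose basic property is the following.

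\medskip\noindent\textbf{Theorem} (Faltings \cite{faltings})
\emph{Up to isomorphism over $\Qb$, there are only finitely many principally polarized abelian varieties of given dimension and bounded Faltings height which are defined over fields of bounded degree.}
\medskip

The natural setting for a generalization is the class of manifolds with a constant scalar curvature K\"ahler (cscK) metric. These are now characterized algebraically by uniform K-stability \cite{bjytd}, \cite{dz}, \cite{trusiani}. On the geometric side, positivity of the CM bundle was proved by Fujiki and Schumacher \cite{fs} on the cscK locus, and by Codogni--Patakfalvi \cite{cp} and Xu--Zhuang \cite{xz} for Fano varieties. On the arithmetic side, Yuan \cite{yuan} has proved a bigness theorem for the admissible canonical bundle of curves, and Andreasson and Berman \cite{ab} have bounded the height of K-semistable toric Fano varieties. We know of no finiteness theorem for $h$ on general cscK manifolds.

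Zhang's argument does not apply to $h$, for two reasons. The CM bundle is not ample on the Hilbert scheme \cite{fr}. Moreover the infimum in (\ref{height}) runs over models of unbounded complexity in every residue characteristic, so no single Hilbert scheme contains them.

\sect{1}{Statement of Results}

Fix $\Qb\subset\mathbb{C}$ and a polynomial $P$. Let $\mathfrak{M}_P$ be the set of isomorphism classes of polarized manifolds $(X,L)$ over $\Qb$ with Hilbert polynomial $P$ such that $\Aut(X,L)$ is finite and $c_1(L)$ contains a cscK metric. Here $L$ is a line bundle, not merely a numerical class. We write $\hgt$ for the absolute logarithmic Weil height and $R_X$ for the Chow form.

\begin{theorem}\label{main}
There are an integer $k_0$ and constants $c>0$ and $C$, depending only on $P$, such that every $(X,L)\in\mathfrak{M}_P$ has an embedding by $|k_0L|$ with
\begin{align*}
h(X,L)\geq c\,\hgt(R_X)-C .
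\end{align*}
\end{theorem}

\begin{corollary}\label{northcott}
For all $d$ and $B$, only finitely many members of $\mathfrak{M}_P$ have $h(X,L)\leq B$ and can be defined over a number field of degree at most $d$.
\end{corollary}

By the theorems of Aubin and Yau, this applies to all canonically polarized manifolds and all polarized manifolds with $c_1=0$. It also applies to K\"ahler--Einstein Fano manifolds with finite automorphism group.

Both statements follow from a properness theorem for the K-energy which holds at all places at once, uniformly in families.

\begin{definition}
A smooth family $\mathfrak{X}\subset S\times\mathbb{P}^M$ of linearly normal manifolds $(X_s,L)$, over a smooth irreducible affine variety $S/\Qb$, is \emph{admissible} if

i) each $\Aut(X_s,L)$ is finite, and each isomorphism class occurs for only finitely many $s$;

ii) some complex fiber has a cscK metric in $c_1(L)$.
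\end{definition}

Let $H(s)$ be the height of $s$ in a fixed affine embedding of $S$. Let $g$ be the Fubini--Study metric of $\mathbb{P}^M$, and let $I$ be Aubin's functional summed over all places (see \S2).

\begin{theorem}\label{family}
For an admissible family there are a dense open set $S^\circ\subset S$ and constants $c>0$ and $C$ such that, for every $s\in S^\circ(\Qb)$ and every arithmetic model $\phi$ of $(X_s,L)$,
\begin{align*}
h(\phi)\geq c\,\big(H(s)+I(\phi,g)\big)-C .
\end{align*}
\end{theorem}

The constants do not depend on the field of definition. They are not effective, and we prove nothing when $\Aut(X,L)$ is infinite. The proof runs as follows.
\begin{flushleft}
\emph{Step one} (\S3). Approximate $\phi$ from above, at all places, by a Fubini--Study metric of bounded degree. Such metrics are parametrized by a variety of finite dimension.\\ \ \\
\emph{Step two} (\S4). Prove the analogue of Theorem \ref{family} over function fields.\\ \ \\
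\emph{Step three} (\S5). Pass to a relative canonical model of the universal family. Its CM height is at most $h(\phi)$, up to a small error.\\ \ \\
\emph{Conclusion}. By step two a certain line bundle on the parameter space is pseudoeffective. The corresponding inequality of heights is Theorem \ref{family}.
\end{flushleft}

Several ideas are borrowed. Step one is Demailly's regularization. At the finite places we base it on Bhatt's vanishing theorem \cite{bhatt}, in the spirit of \cite{seven} and \cite{fgk}. Step two uses the Harder--Narasimhan method of \cite{xiao}, \cite{cp}, \cite{xz} and the minimal model program of Li and Xu \cite{lx}. Step three is related to the regularizations of the entropy in \cite{dz} and \cite{trusiani}, and our use of logarithmic forms comes from Temkin \cite{temkin}.

\sect{2}{Energies at All Places}

Let $\KK$ be a number field or the function field of a complex curve. We pass to finite extensions freely. Sums over places and intersection numbers are normalized so that they do not change under extension.

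Metrics are written additively, $\|\theta\|_\phi=|\theta|e^{-\phi}$. A \emph{constant} is a family $(b_v)$ of real numbers, almost all zero, and its \emph{size} is $\sum_v|b_v|$. Up to constants, our metrics come from models at the finite places and are differences of continuous semipositive metrics at the infinite places. For sections $\theta_j$ without common zeros put $\FS(\theta)=\log\max|\theta_j|$, with the $\ell^2$ norm at infinity. This metric is nef. For a normed space of sections put $\FS=\log\sup|\theta|/\|\theta\|$.

A semipositive metric $\phi$ on $L$ has a Monge--Amp\`ere probability measure at each place. At a finite place it is carried by the components of the special fiber of a model. \emph{The symbol $\int\cdots\MA(\phi)$ includes the sum over all places} unless one place is specified. Thus $u\cdot\phi^n=V\int u\MA(\phi)$ for a function $u$. Put
\begin{align*}
I(\phi,\phi'):=\int(\phi-\phi')\big(\MA(\phi')-\MA(\phi)\big)\geq0 .
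\end{align*}
We use the standard consequences of the local Hodge index theorem (\cite{bbgz}, and \cite[\S1, Appendix A]{bjsyn} for arbitrary places). The functional $I$ satisfies the triangle inequality up to a factor $C_n$, and its balls are convex up to such a factor. There is $\alpha=\alpha(n)\in(0,1)$ such that, for semipositive $\phi_0,\dots,\phi_4$,
\begin{align}\label{holder}
\Big|\int(\phi_1-\phi_2)\big(\MA(\phi_3)-\MA(\phi_4)\big)\Big|\leq C_n\,I(\phi_1,\phi_2)^{\alpha}\max_jI(\phi_j,\phi_0)^{1-\alpha}.
\end{align}
These facts hold at each place and can be summed by H\"older's inequality.

Now fix an admissible family. We may shrink $S$, and so make any given direct image free. Until the end of the proof of Theorem \ref{family}, $C$ depends only on the family, and $C_k$ may also depend on an integer $k$.

Let $x_0,\dots,x_M$ be the coordinates, so that $g=\FS(x)$. The Jacobians
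\begin{align*}
J_{i_0\dots i_n}:=x_{i_0}^{n+1}\,d(x_{i_1}/x_{i_0})\wedge\dots\wedge d(x_{i_n}/x_{i_0})
\end{align*}
are sections of $K+(n+1)L$ without common zeros. Choose $a\geq n+2$ and sections $y_j$ over $\mathfrak{X}$ which generate $(a-n-2)L-K$. For $X=X_s$ define
\begin{align*}
\gamma:=\FS(J),\qquad\gamma':=g+\FS(y),\qquad\phi_0:=(\gamma+\gamma')/a,\qquad\kappa:=\gamma-(n+1)g .
\end{align*}
Then $\phi_0$ is a nef metric on $L$ and $\kappa$ is a metric on $K$. The curvatures of $g$ and $\gamma$ are at most $a$ times that of $\phi_0$. All intersection numbers among these metrics are $O(1+H)$, where $H=H(s)$.

Put $H_v=\log^+|s|_v+c_v$, where $(c_v)$ is a fixed constant, taken as large as needed and equal to zero for function fields. By the Nullstellensatz, two fixed generating families of sections of a line bundle on $\mathfrak{X}$ give metrics that differ by $O(H_v)$. In particular $|\phi_0-g|\leq CH_v$, so we may replace $g$ by $\phi_0$ in Theorem \ref{family}. Define
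\begin{align*}
\Sigma=\Sigma(\phi):=1+H+I(\phi,\phi_0).
\end{align*}

Let $\phi$ be an arithmetic model. Pulling $\cL$ back to a higher normal model does not change $h(\phi)$, and normalized base change does not increase it. By the reduced fiber theorem \cite{blr} we may therefore assume that $\cX$ maps to $\mathbb{P}^M$, that its fibers are geometrically reduced, and that $\cL$ is relatively semiample.

Let $\rho_\phi$ denote the metric on $K$ used in (\ref{height}). At an infinite place $e^{2\rho_\phi}=\MA(\phi)$. At a finite place $\rho_\phi$ is defined at each component $E$ of the special fiber by the sheaf of relative top forms. Then
\begin{align*}
h(\phi)=\Ent(\phi)+\cR(\phi),\qquad\Ent(\phi):=\int(\rho_\phi-\kappa)\MA(\phi),\\
\cR(\phi):=\frac1V\Big(\kappa\cdot\phi^n+\frac{\mu}{n+1}\phi^{n+1}\Big).
\end{align*}
The \emph{mass} of a metric $\rho$ on $K$ is
\begin{align*}
\ms(\rho):=\sum_{v\mid\infty}\tfrac12\log\int_{X_v}e^{2\rho}+\sum_{v\nmid\infty}\max_E(\rho-\rho_\phi)(E).
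\end{align*}
Jensen's inequality gives the only property of the entropy that we need:
\begin{align}\label{jensen}
\int(\rho-\kappa)\MA(\phi)\leq\Ent(\phi)+\ms(\rho).
\end{align}

\begin{lemma}\label{bounds}
$\Ent(\phi)\geq-C$ and $|\cR(\phi)|\leq C\Sigma$.
\end{lemma}
\emph{Proof}\\
The Jacobians are regular along each $E$, and $e^{2\kappa}$ is a fixed multiple of the Fubini--Study volume form. Hence $\ms(\kappa)\leq C$, and (\ref{jensen}) gives the first claim.

Expand $\cR$ in powers of $\varphi=\phi-\phi_0$. The constant term is $O(1+H)$. The terms of order at least two are combinations of numbers $\varphi^2\cdot\Theta$, where $\Theta$ is a product of $n-1$ of the metrics $\phi,\phi_0,\gamma,g$. By the local Hodge index theorem and the curvature bounds above, each is at most $C\sum_j|\varphi^2\phi^j\phi_0^{n-1-j}|=CVI(\phi,\phi_0)$ in absolute value.

The linear term is $\frac nV\beta\cdot\varphi\cdot\phi_0^{n-1}$, where $\beta=\kappa+\frac\mu n\phi_0$. Both $\beta$ and $\varphi$ have degree zero against $L^{n-1}$ on $X$. On such classes the form $(\,\cdot\,)^2\phi_0^{n-1}$ is negative semidefinite by the arithmetic Hodge index theorem \cite{yz}. By Cauchy--Schwarz the linear term is $O\big(((1+H)I(\phi,\phi_0))^{1/2}\big)$. \emph{Q.E.D.}
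\medskip

Put $\phi_t:=(1-t)\phi+t\phi_0$.

\begin{lemma}\label{close}
Given $C_1$, there are $t_0>0$ and $C'$ with the following property. Let $0<t\leq t_0$ and let $W$ be a semipositive metric on $L$. Suppose that $u:=W-\phi_t\geq0$ and $D_0:=\int u\MA(\phi)\leq C_1t\Sigma$. Then
\begin{align*}
\int u\MA(W)\leq D_0+C't^{1+\alpha}\Sigma,\qquad I(W,\phi)\leq C't\Sigma,\qquad|\cR(W)-\cR(\phi)|\leq C't^\alpha\Sigma .
\end{align*}
\end{lemma}
\emph{Proof}\\
Let $D=\int u\MA(\phi_t)$. Then $I(W,\phi_t)=D-\int u\MA(W)$ lies between $0$ and $D$, so $I(W,\phi_0)\leq C(\Sigma+D)$.

Let $\nu$ be a mixed Monge--Amp\`ere measure of metrics chosen among $\phi,\phi_t,\phi_0,W,\gamma,g$. It is at most $C\MA(\tau)$, where $\tau$ is a convex combination of $\phi,\phi_0,W$. Since $u\geq0$, (\ref{holder}) gives
\begin{align}\label{mixed}
0\leq\int u\,d\nu\leq C\big(D+D^\alpha(\Sigma+D)^{1-\alpha}\big).
\end{align}
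The measure $\MA(\phi_t)$ is $(1-t)^n\MA(\phi)$ plus such measures with coefficients $O(t)$. Hence $D\leq D_0+Ct(D+D^\alpha\Sigma^{1-\alpha})$. For small $t$ this gives first $D\leq C't\Sigma$, and then $D\leq D_0+C't^{1+\alpha}\Sigma$. This proves the first inequality. The second follows because $I(\phi_t,\phi)\leq Ct\Sigma$.

The difference $\cR(W)-\cR(\phi_t)$ is a fixed linear combination of integrals as in (\ref{mixed}), so it is $O(t^\alpha\Sigma)$. Finally $t\mapsto\cR(\phi_t)$ is a polynomial of degree at most $n+1$, bounded by $C\Sigma$ on $[0,1]$ by Lemma \ref{bounds}. Thus $|\cR(\phi_t)-\cR(\phi)|\leq Ct\Sigma$. \emph{Q.E.D.}

\sect{3}{Reduction to Bounded Degree}

In this section $\KK$ is a number field. Fix $k\geq1$, and give $H^0(X,K+(k+n+1)L)$ the norms
\begin{align*}
\|\theta\|_v^2&=\int_{X_v}|\theta|^2e^{-2k\phi-2(n+1)g}&&(v\mid\infty),\\
\|\theta\|_v&=\max_E\,\big(|\theta|e^{-\rho_\phi-k\phi-(n+1)g}\big)(E)&&(v\nmid\infty).
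\end{align*}
After extending $\KK$ the latter are defined by a lattice, and they commute with further extension because the fibers of $\cX$ are geometrically reduced. Let $\psi$ be the associated Fubini--Study metric. By definition,
\begin{align}\label{masspsi}
\ms\big(\psi-k\phi-(n+1)g\big)\leq C_k .
\end{align}

\begin{proposition}\label{ot}
$\psi\geq k\phi+\gamma$ at the finite places, and $\psi\geq k\phi+\gamma-C$ at the infinite places.
\end{proposition}

At the finite places we use the following theorem. We write $\cY^+$ for the absolute integral closure of $\cY$.

\medskip\noindent\textbf{Theorem} (Bhatt \cite{bhatt})
\emph{Let $\cO$ be the ring of integers of a $p$-adic field. Let $\cY$ be integral, projective and flat of relative dimension $n$ over $\cO$, and let $\cO(1)$ be semiample and big. Then $H^i(\cY^+/p,\cO(l))=0$ if $l\geq0$ and $i>0$, and also if $l<0$ and $i<n$.}
\medskip

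Each vanishing says that $p$ is surjective on $H^i(\cY^+,\cO(l))$ and injective on $H^{i+1}(\cY^+,\cO(l))$. Therefore $p$ may be replaced by any nonzero element $\varpi$ of the maximal ideal.

\medskip\noindent\emph{Proof of Proposition \ref{ot}}\\
Fix a place. By continuity it suffices to consider a closed point $x$, which we may take to be rational over the local field. After a unitary, respectively integral, change of coordinates, $x=[1:0:\dots:0]$. We use $x_0$ to trivialize $L$ near $x$, and write $J=J_{0\dots n}$.

Let the place be infinite. After a further unitary change, $|J(x)|\geq\frac12e^{\gamma(x)}$ and $\{x_1=\dots=x_n=0\}$ is a finite reduced subscheme of $X$. The curvature of $k\phi+(n+1)g$ is at least that of $(n+1)g$. The Ohsawa--Takegoshi--Manivel theorem \cite{demailly}, applied to the section $(x_1,\dots,x_n)$ of $L^{\oplus n}$, gives $\theta$ with $|\theta(x)|=e^{k\phi(x)}|J(x)|$ and $\|\theta\|\leq C_n$. Here we prescribe the value zero at the other points of the subscheme. This is the claim.

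Let the place be finite, with valuation ring $\cO$. We enlarge $\cO$ whenever necessary. For a general integral change of coordinates fixing $x$, the sections $x_0,\dots,x_n$ have no common zero on $\cX$, and $|J(x)|=e^{\gamma(x)}$. Choose a section of a multiple $dk\cL$ which generates it along the closure of $x$. Let $e$ be a $d$-th root of this section, defined on a finite normal cover $\cY\to\cX$, and fix a point of $\cY$ above $x$. Then $\|e\|_{k\phi}$ is largest at $x$. We rescale $e$ so that it is a regular section of $\cO(k)$ on $\cY$.

Let $w$ be a regular section of some $\cO(j-k)$ on $\cX$, with $w(x)\neq0$, which vanishes on the rest of the scheme $\{x_1=\dots=x_n=0\}\subset X$. Put $b=we\in H^0(\cY,\cO(j))$. Let $\varpi$ be $b(x)$ times a uniformizer. The Koszul complex of $(x_0^{j+1},x_1,\dots,x_n)$ is exact, and its connecting map sends $b$ to
\begin{align*}
\xi=\Big[\frac{b}{x_0^{j+1}x_1\cdots x_n}\Big]\in H^n(\cY,\cO(-n-1)).
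\end{align*}

We claim that $\xi$ is not the sum of a multiple of $\varpi$ and a torsion element. Suppose that it is. By Bhatt's theorem $H^n(\cY^+,\cO(-n-1))$ is torsion free, so $\xi$ vanishes on $\cY^+/\varpi$. The terms of the Koszul complex have no cohomology on $\cY^+/\varpi$ in degrees $0<i<n$. Hence $b=b_0x_0^{j+1}+\sum_{i\geq1}b_ix_i$ on $\cY^+/\varpi$. The section $b_0$ has degree $-1$, so it is zero. Evaluation at $x$ now shows that $\varpi$ divides $b(x)$, which is false.

Thus some $\cO$-linear functional on $H^n(\cY,\cO(-n-1))$ has absolute value at least $|b(x)|$ on $\xi$. By duality it is given by a section $\omega$ of $\omega_{\cY/\cO}(n+1)$. Put $\theta=\operatorname{Tr}_{\cY/\cX}(e\,\omega)$. The trace maps $\omega_{\cY/\cO}$ to $\omega_{\cX/\cO}$, so
\begin{align*}
\|\theta\|\leq\max\|e\|_{k\phi}=|e(x)|e^{-k\phi(x)}.
\end{align*}
On the generic fiber, the value of the functional on $\xi$ is the sum of the residues of $w\theta/(x_0^{j+1}x_1\cdots x_n)$ at the points of $\{x_1=\dots=x_n=0\}$. Only $x$ contributes, and its residue is $\pm w(x)\theta(x)/J(x)$. Therefore $|\theta(x)|\geq|e(x)||J(x)|$, and $\psi(x)\geq k\phi(x)+\gamma(x)$. \emph{Q.E.D.}
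\medskip

Put $q=k+a$, and fix a frame of the spaces $H^0(X_s,qL)$ over $S$. Let $r$ be their dimension.

\begin{lemma}\label{osc}
At a place $v$, let $\chi=\FS(\theta)$, where the $\theta_j$ are at most $C_k$ sections of $qL$ without common zeros. Then
\begin{align*}
\osc(\chi-qg)\leq C_k\big(I_v(\chi/q,g)+H_v\big).
\end{align*}
\end{lemma}
\emph{Proof}\\
Rescale the $\theta_j$ so that their largest coordinate in the frame has absolute value one. Then $\chi-qg\leq C_kH_v$.

Let $R_1$ be the resultant on $X_s$ of one generic linear combination of the $\theta_j$ and $n$ generic linear forms. Let $R_2$ be the resultant of $n+1$ generic linear combinations of the $\theta_j$. These are polynomials in the generic coefficients, and their coefficients are regular in $(s,\theta)$. Up to $O(H_v)$, the logarithms of their largest coefficients are the local intersection numbers (\cite{philippon}, \cite{bgs}, \cite{zhang})
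\begin{align*}
\log\|R_1\|=V\int_{X_v}(\chi-qg)\MA(g),\qquad\log\|R_2\|=(n+1)q^{n+1}V\,\mathcal{E}_v(\chi/q-g).
\end{align*}
Here $\mathcal{E}_v$ is the Monge--Amp\`ere energy.

Since $X_s$ is irreducible, $R_1\neq0$ whenever $\theta\neq0$. The Nullstellensatz gives $\log\|R_1\|\geq-C_kH_v$. Now $\mathcal{E}_v(\varphi)\geq\int\varphi\MA(g)-I_v(g+\varphi,g)$, so $\log\|R_2\|\geq-C_k(I_v+H_v)$. Finally $R_2$ vanishes whenever the $\theta_j$ vanish at a point $x\in X_s$. Applying the Nullstellensatz in $(s,\theta,x)$, we get $(\chi-qg)(x)\geq C_k\log\|R_2\|-C_kH_v$ for all $x$. \emph{Q.E.D.}
\medskip

We also need the absolute Siegel lemma. For a basis $e_1,\dots,e_r$ of a normed space, Hermitian at infinity, put
\begin{align*}
\delta_v=\sum_i\log\|e_i\|_v-\log\|e_1\wedge\dots\wedge e_r\|_v\geq0 .
\end{align*}
Then
\begin{align}\label{orth}
\Big\|\sum c_ie_i\Big\|_v\geq e^{-\delta_v}\max_i|c_i|_v\|e_i\|_v .
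\end{align}

\noindent\textbf{Theorem} (Roy, Thunder \cite{rt})
\emph{Over $\overline{\KK}$ there is a basis such that $\sum_v\delta_v$ is bounded in terms of $r$ alone. If $\KK$ is a function field, this sum can be made arbitrarily small.}

\begin{proposition}\label{level}
Fix $C_2$, and let $k$ be large in terms of $C_2$. Suppose that $\Ent(\phi)\leq C_2\Sigma$ and that $\Sigma$ is large in terms of $k$. Then there are sections $\theta_1,\dots,\theta_{2r}$ of $qL$ over $\Qb$, without common zeros, and a metric $\chi=\FS(\theta)+\mbox{constant}$, such that

i) $\chi\geq k\phi+a\phi_0$;

ii) $\int(\chi-k\phi-a\phi_0)\MA(\phi)\leq\Ent(\phi)+C_k$;

iii) the point $z=(s,[\theta])\in S\times\mathbb{P}^{2r^2-1}$ has $\hgt(z)\leq C_k\Sigma$.
\end{proposition}
\emph{Proof}\\
Let $\chi_1=\psi+\gamma'$, increased by a constant of bounded size. It satisfies i) by Proposition \ref{ot}, and ii) by (\ref{jensen}) and (\ref{masspsi}). Lemma \ref{close}, with $W=\chi_1/q$ and $t=a/q$, gives $I(\chi_1/q,\phi_0)\leq C_k\Sigma$. By Lemma \ref{osc}, $\sum_v\osc(\chi_1-qg)\leq C_k\Sigma$.

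Give $H^0(X,qL)$ the sup norms of $\chi_1$, replaced at infinity by Hermitian norms within a bounded factor. Their Fubini--Study metric is $\chi_1$, up to an error of size $C_k$. Let $|\cdot|_v$ be the max norm in the frame. The bound on the oscillation and the Nullstellensatz give
\begin{align*}
e^{-b'_v}|\cdot|_v\leq\|\cdot\|_v\leq e^{b''_v}|\cdot|_v,\qquad\sum_v(b'_v+b''_v)\leq C_k\Sigma .
\end{align*}
Take a basis $e_i$ as in the Siegel lemma. Put $\eta_i=\sum_v\log\|e_i\|_v$ and $\eta=\max\eta_i$. Each $e_i$ occurs in the expansion of some vector of the frame, so (\ref{orth}) gives $\eta\leq\sum b''_v+C_k$.

Choose positive integers $p_i$ with $|\log p_i-(\eta-\eta_i)|\leq1$. The class group is finite, Dirichlet's unit theorem holds, and we may extract roots. Hence there are $\alpha_i\in\Qb^{\,*}$ such that
\begin{align*}
\log\|\alpha_ie_i\|_v+\log^+|p_i|_v=\begin{cases}0,&v\nmid\infty,\\ \eta+O(1),&v\mid\infty .\end{cases}
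\end{align*}
Let $\theta$ consist of the sections $\alpha_ie_i$ and $p_i\alpha_ie_i$. By (\ref{orth}), $\FS(\theta)$ differs from $\chi_1$ by a constant and an error of size $C_k$. So a suitable $\chi=\FS(\theta)+\mbox{constant}$ satisfies i) and ii). Finally
\begin{align*}
\hgt([\theta])=\sum_v\log\max_j|\theta_j|_v\leq\sum_vb'_v+\eta+C_k\leq C_k\Sigma .
\end{align*}
\emph{Q.E.D.}

\sect{4}{Families over Curves}

In this section $\KK$ is the function field of a smooth projective complex curve $\Gamma$, and $h$ is the CM degree.

\begin{proposition}\label{curves}
There is a constant $C_0$, depending only on the admissible family, with the following property. Let $s\in S(\KK)$ lie in no proper subvariety defined over $\Qb$. Let $W$ be a relatively ample normal model of $(X_s,L)$ over $\Gamma$. Then
\begin{align*}
H(s)+I(W,\phi_0)\leq C_0\,h(W).
\end{align*}
\end{proposition}

We first record how the cscK hypothesis enters. Since the automorphism groups are finite, the cscK fibers form a Euclidean open set \cite{fs}. This set contains a point which is generic over $\Qb$. The K-energy of that fiber is coercive \cite{bdl}, and the coercivity threshold is continuous in the K\"ahler class \cite[Theorem C]{bjsyn}. By the slope formula \cite{bhj2} there is $\sigma>0$ such that
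\begin{align}\label{uniform}
M^{\rm NA}\geq\sigma J^{\rm NA}
\end{align}
for all normal ample test configurations of $(X,L+tK)$ and all small rational $t\geq0$. This is an algebraic property, and $\overline{\KK}\cong\mathbb{C}$ as extensions of $\Qb(S)$. So (\ref{uniform}) holds for $X=X_s$ over $\overline{\KK}$, with the same $\sigma$.

After base change and resolution, $W$ is a relatively semiample line bundle on a smooth model $f:\cY\to\Gamma$. We write $K$ also for $K_{\cY/\Gamma}$, and $\fb$ for the class of a fiber. Adding a multiple of $\fb$, we arrange that $W^{n+1}=0$. Then $h(W)=K\cdot W^n/V$. Fix $b\geq0$ such that $W+b\fb$ is semiample and big.

Let $\cF^\lambda$ be the part of slope $\geq\lambda$ in the Harder--Narasimhan filtration of $f_*(qW)$, viewed as a subspace of $H^0(X,qL)$. This filtration is multiplicative and linearly bounded. Let $\lambda_{\max}$ be its asymptotic maximal slope, and let $\vol(\lambda)=\lim n!\,q^{-n}\dim\cF^{q\lambda}H^0(X,qL)$. The asymptotic mean slope is $W^{n+1}/((n+1)V)=0$. Hence (see \cite{bc})
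\begin{align}\label{mean}
\int_{-\infty}^{\lambda_{\max}}(V-\vol(\lambda))\,d\lambda=V\lambda_{\max}.
\end{align}

\noindent\textbf{Theorem} (Berndtsson, P\u{a}un \cite{bp}; P\u{a}un, Takayama \cite{pt})
\emph{Let $N$ be a line bundle on $\cY$, and let $\tau$ be a semipositive singular metric on $N-\lambda\fb$. Let $\theta$ be a section of $mK+N$ on the generic fiber such that $|\theta|^{2/m}e^{-2\tau/m}$ is integrable on the general fibers. Then $\theta$ lies in the part of slope $\geq\lambda$ of $f_*(mK+N)$.}
\medskip

For $m=1$ this is the positivity of the adjoint direct image twisted by a multiplier ideal. For $m>1$ one applies that case to $(m-1)K+N$, with the metric obtained by combining $\tau$ and the $m$-Bergman metric.

\begin{lemma}\label{slope}
$h(W)\geq\sigma\lambda_{\max}$.
\end{lemma}
\emph{Proof}\\
Let $t>0$ be small and rational, and put $V_t=(L+tK)^n$. Let $e(t)$ be the upper limit, over divisible $m$, of $t/m$ times the slope of $f_*(m(K+W/t))$. Riemann--Roch on $\Gamma$ and differentiability of the volume \cite{bfj} give
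\begin{align}\label{upper}
e(t)\leq\frac{\vol(W+b\fb+tK)}{(n+1)V_t}-b=t\,h(W)+o(t).
\end{align}

Take $q$ large. Choose a basis $\theta_j$ of $H^0(X,qL)$ adapted to $\cF$, and let $\lambda_j$ be the slopes, rounded down to integers. These data define a test configuration. Let $(\mathcal{T},\cL)$ be its pullback to a dominant simple normal crossings test configuration, compactified over $\mathbb{P}^1$. Put $K^{\log}=K_{\mathcal{T}/\mathbb{P}^1}+\mathcal{T}_{0,\rm red}-\mathcal{T}_0$. As in \cite{lx}, by \cite{bchm} the bundle $\cL+tK^{\log}$ has a relative ample model $\cL_t$. It is a birational contraction of $\mathcal{T}$ and a normal test configuration for $(X,L+tK)$. Its energy $e_q(t)=\cL_t^{n+1}/((n+1)V_t)$ extends to a $C^1$ function of $t$ by \cite{bfj}, and
\begin{align}\label{flow}
e_q'(t)=M^{\rm NA}(\cL_t)\geq\sigma\big(\lambda_{\max}(\cL_t)-e_q(t)\big)
\end{align}
by (\ref{uniform}). As $q\to\infty$ we have $e_q(0)\to0$ and $\lambda_{\max}(\cL_0)\to\lambda_{\max}$ \cite{bc}. The bundle $K+(n+1)L$ is globally generated, the weights $\lambda_j/q$ are uniformly bounded, and $K^{\log}$ dominates the pullback of $K_X$. Hence $\lambda_{\max}(\cL_t)\geq\lambda_{\max}(\cL_0)-O(t)$, uniformly in $q$.

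We claim that $e_q(t)\leq e(t)$. Let $\theta\in H^0(X,m(K+L/t))$ have weight $\geq\lambda$ for $\cL_t$. Let $\nu$ be a divisorial valuation on $X$, with log discrepancy $A(\nu)$. Since $(\mathcal{T},\mathcal{T}_{0,\rm red})$ is log canonical, for all $c\geq0$ we have (see \cite[\S4]{bhj1})
\begin{align*}
\lambda-c\,\nu(\theta)\leq\frac{m}{tq}\max_j\big(\lambda_j-c\,\nu(\theta_j)\big)+c\,mA(\nu).
\end{align*}
By the minimax theorem, the polytope
\begin{align*}
\Pi=\Big\{w_j\geq0,\ \ \sum w_j=\frac{m}{tq},\ \ \sum w_j\lambda_j\geq\lambda\Big\}
\end{align*}
contains a point with $\sum w_j\nu(\theta_j)\leq\nu(\theta)+mA(\nu)$.

Let $\lambda'<\lambda$. The filtration is multiplicative, and bundles on $\Gamma$ of large minimal slope are globally generated. So $\frac mtW-\lambda'\fb$ has a semipositive metric which, on the general fibers, is no more singular than $\max_{w\in\Pi}\sum w_j\log|\theta_j|$. Combine this metric, with weight $1-\varepsilon$, with a smooth semipositive metric on $\frac mt(W+b\fb)$. Since $A(\nu)>0$, the section $\theta$ is then integrable in the sense of the theorem above. Letting $\varepsilon\to0$ and $\lambda'\to\lambda$, we find that $\theta$ lies in the part of slope $\geq\lambda$. Averaging over an adapted basis proves the claim.

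Now integrate (\ref{flow}), using $e_q\leq e\leq O(t)$, and let $q\to\infty$. We get $e(t)\geq\sigma t\lambda_{\max}-O(t^2)$. Comparison with (\ref{upper}) proves the lemma. \emph{Q.E.D.}
\medskip

Fix $\varepsilon>0$ and put $\Lambda=4V(n+2)^n\lambda_{\max}+\varepsilon$. By (\ref{mean}),
\begin{align}\label{codim}
V-\vol(-\Lambda)\leq\tfrac14(n+2)^{-n}.
\end{align}

\begin{lemma}\label{xiao}
Let $Q$ be a nef metric on a line bundle $Q_X$ such that $aL-Q_X$ is nef. Then $Q\cdot W^n\geq-C\Lambda$. If $Q_X$ is ample, then
\begin{align*}
Q\cdot W^n\geq\frac{V\,Q^{n+1}}{2(n+1)\,Q_X^n}-C\Lambda .
\end{align*}
\end{lemma}
\emph{Proof}\\
We follow Xiao \cite{xiao}. Choose a fine rational subdivision of $[-b',-\Lambda]$, with $b'$ large; we may assume $\Lambda$ rational. For $\lambda$ in the subdivision, let $M_\lambda$ be the moving part of $|q(W-\lambda\fb)|$ divided by $q$, on a common resolution. These divisors are nef, $M_{-b'}=W+b'\fb$, and $(M_\lambda^n)_X\to\vol(\lambda)$ as $q\to\infty$. For $\lambda'<\lambda$ the divisor $M_{\lambda'}-M_\lambda-(\lambda-\lambda')\fb$ is effective up to numerical equivalence. Therefore
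\begin{align*}
Q\cdot M_{\lambda'}^n\geq Q\cdot M_\lambda^n+n(\lambda-\lambda')\,(Q\cdot M_\lambda^{n-1})_X .
\end{align*}
On $X$ the divisor $L-M_\lambda$ is effective and $aL-Q_X$ is nef, so
\begin{align*}
Q_X\cdot(L^{n-1}-M_\lambda^{n-1})\leq a\,(L^n-M_\lambda^n)_X .
\end{align*}
Summing over the subdivision and using (\ref{mean}), we obtain
\begin{align*}
0\leq Q\cdot M_{-\Lambda}^n\leq Q\cdot W^n+naV\Lambda+naV\lambda_{\max}+o(1).
\end{align*}
This is the first claim. By Siu's inequality $Q-c\fb$ is big for $c<Q^{n+1}/((n+1)Q_X^n)$. Hence $Q\cdot M_{-\Lambda}^n\geq c\,(M_{-\Lambda}^n)_X$, and $(M_{-\Lambda}^n)_X\geq V/2$ by (\ref{codim}). \emph{Q.E.D.}

\medskip\noindent\emph{Proof of Proposition \ref{curves}}\\
The bundle $qL$ separates $q$-jets. By (\ref{codim}), for large $q$ the base ideal $\mathfrak{b}$ of $\cF^{-q\Lambda}H^0(X,qL)$ has order less than $q/(n+2)$ at every point. So the multiplier ideal of $\mathfrak{b}^{(n+2)/q}$ is trivial. By the positivity theorem with $m=1$, all slopes of $U=f_*(K+(n+2)W)$ are at least $-(n+2)\Lambda$.

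Apply the Siegel lemma to $U$. After a finite base change, $U$ is generically spanned by line subbundles of degree at least $-(n+2)\Lambda-\varepsilon$. A line bundle of positive degree acquires a section on a finite cover. We therefore obtain a basis $e_i$ of $H^0(X,K+(n+2)L)$ over $\overline{\KK}$ such that
\begin{align*}
Q:=\FS(e)\leq K+(n+2)W+B,
\end{align*}
where $B$ is a constant of total degree at most $C\Lambda$. The difference of the two sides is vertical and effective, so
\begin{align*}
Q\cdot W^n\leq Vh(W)+C\Lambda .
\end{align*}
Put $\Delta=h(W)+\Lambda$. We may assume that $a$ was chosen so large that Lemma \ref{xiao} applies to $Q$ and $\gamma$. It gives $Q^{n+1}\leq C\Delta$.

The bundle $K+(n+2)L$ is very ample, and $Q^{n+1}$ is the height of the Chow form of the embedding by the $e_i$. Let $T$ be the matrix which expresses the $e_i$ in a fixed frame over $S$. The map sending $(s,T)\in S\times PGL$ to this Chow form is quasi-finite. This follows from condition i) in the definition of admissibility, because $K+(n+2)L$ determines $L$ up to finitely many choices. For a quasi-finite map of varieties over the constant field, the height of a point is at most a fixed multiple of the height of its image. Hence
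\begin{align*}
H(s)+\hgt(T)\leq C\Delta .
\end{align*}
It follows that $\gamma+g\leq Q+B'$ for a constant $B'$ of total degree at most $C\Delta$. Thus $(\gamma+g)\cdot W^n\leq C\Delta$. By Lemma \ref{xiao}, $\gamma\cdot W^n\geq-C\Lambda$. So $g\cdot W^n\leq C\Delta$, and therefore $\phi_0\cdot W^n\leq C\Delta$.

Since $W^{n+1}=0$ and $\phi_0^{n+1}\geq0$, Aubin's inequality $I\leq(n+1)(I-J)$ gives
\begin{align*}
I(W,\phi_0)\leq\frac{n+1}{V}\Big(\phi_0\cdot W^n-\frac{\phi_0^{n+1}}{n+1}\Big)\leq C\Delta .
\end{align*}
By Lemma \ref{slope}, $\Delta\leq Ch(W)+\varepsilon$. Let $\varepsilon\to0$. \emph{Q.E.D.}

\sect{5}{Canonical Models and Heights}

We now prove Theorem \ref{family}. Suppose that it fails for a constant $c\in(0,1]$, to be chosen at the end. The variety $S$ has only countably many subvarieties. So there is a generic sequence $s_i\in S(\Qb)$, meaning that each proper subvariety contains only finitely many terms, and there are models $\phi_i$ with
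\begin{align*}
h(\phi_i)\leq c\,\Sigma_i-i,\qquad\Sigma_i=\Sigma(\phi_i).
\end{align*}
By Lemma \ref{bounds}, $\Sigma_i\to\infty$ and $\Ent(\phi_i)\leq C\Sigma_i$. Fix a large integer $m$ and then a much larger $k$. Put
\begin{align*}
\ell=k+(m+1)a,\qquad t=(m+1)a/\ell .
\end{align*}
The symbols $O(1)$ and $o(\Sigma_i)$ refer to $i\to\infty$ with $m$ and $k$ fixed. The constants $C$ remain independent of $m$, $k$ and $c$.

Proposition \ref{level} gives metrics $\chi_i$ and points $z_i$ with $\hgt(z_i)=O(\Sigma_i)$. After passing to a subsequence, the $z_i$ are generic in an irreducible subvariety of $S\times\mathbb{P}^{2r^2-1}$. This subvariety dominates $S$. Let $Z$ be a projective closure of it, and pull the family back to $Z$. On a suitable model of the total space, the sections $x,J,y,\theta$ define morphisms to projective spaces. We use the letters $g,\gamma,\gamma',\chi$ also for the resulting globally generated line bundles.

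\medskip\noindent\textbf{Theorem} (Abramovich, Karu \cite{ak})
\emph{After an alteration of $Z$ and a modification of the total space, the family $f:\cY\to Z$ is weakly semistable. That is, $Z$ is smooth, and $f$ is toroidal and equidimensional, with reduced fibers and no horizontal boundary.}
\medskip

We lift the $z_i$ to the new base; they remain generic and of height $O(\Sigma_i)$. Consider the line bundle
\begin{align*}
N=\chi+m\big(K_{\cY/Z}+(n+1)g+\gamma'\big).
\end{align*}
On the generic fiber it is $\ell L$ plus an effective divisor which is exceptional over $X$.

Locally on $Z$ we can write $N/m\sim_{\mathbb{Q}}K_{\cY/Z}+\Delta$, where $\Delta$ is a general member of a semiample system, with small coefficients. Then $(\cY,\Delta)$ is klt and locally stable over $Z$. By \cite{bchm}, $N$ has a relative ample model $(\cY^c,\ell W)$, whose generic fiber is $(X,\ell L)$. Since $Z$ is smooth, $(\cY^c,\Delta^c)\to Z$ is again locally stable \cite[Theorem 4.54, Corollary 4.57]{kollar}. On a common resolution $\cY'$ of $\cY$ and $\cY^c$ put
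\begin{align*}
\rho:=\frac{\ell W-\chi}{m}-(n+1)g-\gamma' .
\end{align*}
This $\mathbb{Q}$-line bundle extends the canonical bundle of $X$.

Fix a metric on $W$ which is semipositive on the fibers, and give $g,\gamma,\gamma',\chi$ their Fubini--Study metrics. Restricting $\rho$ to the fiber over $z_i$ gives a metric $\rho_i$ on $K_{X_{s_i}}$. Define $W_i$ by
\begin{align*}
\ell W_i=\chi_i+m\big(\rho_i+(n+1)g+\gamma'\big).
\end{align*}
It is the restriction of $W$, up to a constant, and so it is semipositive.

\begin{lemma}\label{mass}
After a fixed constant is added to $\rho$, we have $\rho_i\geq\kappa$ and $\ms(\rho_i)\leq o(\Sigma_i)$.
\end{lemma}
\emph{Proof}\\
The Jacobians are sections of $K_{\cY/Z}+(n+1)g$. So the globally generated bundle $\chi+m\gamma+m\gamma'$ is contained in $N$, and hence in its moving part $\ell W$. It follows that $\rho-\kappa$ is effective on $\cY'$. Likewise $K_{\cY/Z}-\rho$ is effective. The sections defining these divisors have norms bounded by a fixed constant. This proves the first claim. It also reduces the second to a bound for the mass of a fixed metric on $K_{\cY/Z}$, restricted to the fibers.

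The fibers of $f$ are reduced and there is no horizontal boundary, so $K_{\cY/Z}$ is the relative log canonical bundle. Hence $\cY$ is covered by finitely many Zariski open sets, on each of which $K_{\cY/Z}$ is generated by a form
\begin{align*}
\zeta=d\log u_1\wedge\dots\wedge d\log u_n .
\end{align*}
The $u_j$ are regular functions, invertible off the boundary. By compactness, and by spreading out at almost all places, there is a fixed constant $(c_v)$ such that each $v$-adic point of $\cY$ lies in a chart with $\|\zeta\|_v\geq e^{-c_v}$. At the infinite places we may also require that $|\log|u_j||\leq O(1+\beta_v)$ there, where $\beta_v\geq0$ is a local height of the image point in $Z$ relative to the boundary.

Let $v$ be finite, and let $E$ be a component of the special fiber of the model underlying $\phi_i$. Since $E$ has multiplicity one, each $u_j$ is a scalar times a unit at the generic point of $E$. So $\zeta$ is regular along $E$, and $v$ contributes at most $c_v$ to the mass.

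Let $v$ be infinite. The maps $(u_1,\dots,u_n)$ have bounded degree on the fibers, so the volume of the fiber over $z_i$ is $O((1+\beta_v(z_i))^n)$. Since $\sum_v\beta_v(z_i)=O(\Sigma_i)$, concavity of the logarithm gives $\ms(\rho_i)\leq O(\log\Sigma_i)$. \emph{Q.E.D.}
\medskip

Define
\begin{align*}
M_i:=\frac1V\Big(\rho_i\cdot W_i^n+\frac{\mu}{n+1}W_i^{n+1}\Big)=\cR(W_i)+\int(\rho_i-\kappa)\MA(W_i).
\end{align*}

\begin{proposition}\label{above}
If $t$ is small, then for large $i$ we have $I(W_i,\phi_i)\leq Ct\Sigma_i$ and
\begin{align*}
M_i\leq h(\phi_i)+C(m^{-1}+t^\alpha)\Sigma_i+o(\Sigma_i).
\end{align*}
\end{proposition}
\emph{Proof}\\
We drop the index $i$. Put $u=W-\phi_t$. Since $\ell\phi_t=k\phi+(m+1)a\phi_0$,
\begin{align*}
\ell u=(\chi-k\phi-a\phi_0)+m(\rho-\kappa).
\end{align*}
Both terms are nonnegative, by Proposition \ref{level} i) and Lemma \ref{mass}. By Proposition \ref{level} ii), (\ref{jensen}) and Lemma \ref{mass},
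\begin{align*}
\ell D_0=\ell\int u\MA(\phi)\leq(m+1)\Ent(\phi)+o(\Sigma).
\end{align*}
As $\ell t=(m+1)a$, this gives $D_0\leq Ct\Sigma$, and Lemma \ref{close} applies. It gives the bound on $I(W,\phi)$, and also
\begin{align*}
\int(\rho-\kappa)\MA(W)\leq\frac\ell m\int u\MA(W)\leq\frac{m+1}{m}\Ent(\phi)+Ct^\alpha\Sigma+o(\Sigma).
\end{align*}
Add the inequality $\cR(W)\leq\cR(\phi)+Ct^\alpha\Sigma$, and use $\Ent(\phi)\leq C\Sigma$. \emph{Q.E.D.}

\begin{proposition}\label{below}
$C_0M_i\geq H(s_i)+I(W_i,\phi_0)-o(\Sigma_i)$.
\end{proposition}
\emph{Proof}\\
Replace $Z$ by a smooth modification which maps to the projective closure of $S$, and over which the main component of $\cY'$ is flat. The numbers $M_i$ and $I(W_i,\phi_0)$ do not change when a constant is added to $W_i$. They are combinations of heights of the fiber over $z_i$. Such a height is, up to $O(1)$, a Weil height of $z_i$ for the corresponding Deligne pairing \cite{zhang}. Thus $M_i$, $I(W_i,\phi_0)$ and $H(s_i)$ are Weil heights for certain $\mathbb{Q}$-line bundles $\mathcal{M}$, $\mathcal{I}$ and $\mathcal{H}$ on $Z$.

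Let $\Gamma\to Z_{\mathbb{C}}$ be the normalization of a very general member of a covering family of curves. Its generic point maps to a point $s\in S(\mathbb{C}(\Gamma))$ which is generic over $\Qb$. By local stability, $\cY^c_\Gamma$ is a normal model of $X_s$ on which $W$ is relatively ample, and $\ell W/m=K_{\cY^c_\Gamma/\Gamma}+\Delta^c_\Gamma$ locally over $\Gamma$.

Let $E$ be a component of a fiber of $\cY^c_\Gamma$. The divisor $\Delta^c_\Gamma$ does not contain $E$, and the general divisor $\Delta$ does not contain the center of $E$ on $\cY$. So along $E$ the bundle $\rho$ is the relative canonical bundle. The measure $\MA(W)$ is carried by these components, and therefore $\deg_\Gamma\mathcal{M}=h(W|_\Gamma)$. Also $\deg_\Gamma\mathcal{I}=I(W|_\Gamma,\phi_0)$ and $\deg_\Gamma\mathcal{H}=H(s)$. By Proposition \ref{curves}, the bundle
\begin{align*}
\mathcal{D}=C_0\mathcal{M}-\mathcal{H}-\mathcal{I}
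\end{align*}
has nonnegative degree on $\Gamma$. By \cite{bdpp} it is pseudoeffective. (If $Z$ is a point there is nothing to prove.)

For ample $\mathcal{A}$ and rational $\varepsilon>0$, a multiple of $\mathcal{D}+\varepsilon\mathcal{A}$ is effective. Its height is bounded below along the generic sequence $z_i$. Since $\hgt_{\mathcal{A}}(z_i)=O(\Sigma_i)$ and $\Sigma_i\to\infty$, we conclude that $\hgt_{\mathcal{D}}(z_i)\geq-o(\Sigma_i)$. \emph{Q.E.D.}

\medskip\noindent\emph{Conclusion of the proof of Theorem \ref{family}}\\
The quasi-triangle inequality and Propositions \ref{above} and \ref{below} give
\begin{align*}
\Sigma_i&\leq1+H(s_i)+C\,I(W_i,\phi_0)+Ct\Sigma_i\\
&\leq C\big(c+m^{-1}+t^\alpha\big)\Sigma_i+o(\Sigma_i).
\end{align*}
Here $C$ depends only on the family. Choose $c$ small, then $m$ large, then $k$ large, so that $C(c+m^{-1}+t^\alpha)<1$. Letting $i\to\infty$ gives a contradiction. \emph{Q.E.D.}

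\medskip\noindent\emph{Proof of Theorem \ref{main} and Corollary \ref{northcott}}\\
By Matsusaka's theorem there is $k_0$ such that $k_0L$ is very ample without higher cohomology for all $(X,L)\in\mathfrak{M}_P$. The bundle $k_0L$ determines $L$ up to finitely many choices, so $\Aut(X,k_0L)$ is finite. Consider the part of the Hilbert scheme parametrizing smooth connected linearly normal nondegenerate subvarieties with finite stabilizer in $G=PGL(M+1)$, where $M+1=P(k_0)$.

Let $T$ be an irreducible component of the closure of the set of points coming from $\mathfrak{M}_P$. It is $G$-invariant. A dense open subset of a component of a general linear section of $T$ is a smooth affine variety $S$ such that $G\times S\to T$ is dominant and quasi-finite. The family over $S$ is admissible, since the cscK points are dense in $T$ and invariant under $G$. Theorem \ref{family} applies to all members of $\mathfrak{M}_P$ in the image of $G\times S^\circ$, which contains a dense invariant open subset of $T$.

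By Noetherian induction, finitely many admissible families cover $\mathfrak{M}_P$, with $h(X_s,L)\geq cH(s)-C$ on each of them. Since $\hgt(R_{X_s})\leq C(1+H(s))$, this proves Theorem \ref{main}.

These families are defined over one number field, and in each of them an isomorphism class occurs a bounded number of times. If $(X,L)$ is defined over a field of degree at most $d$, the corresponding point $s$ therefore has boundedly many conjugates. If moreover $h(X,L)\leq B$, then $H(s)$ is bounded. Northcott's theorem leaves finitely many points $s$, and Corollary \ref{northcott} follows. \emph{Q.E.D.}

\end{document}
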